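\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\veps}{\varepsilon}

\title[Toral eigenfunctions beyond the Stein--Tomas exponent]{$L^p$ bounds for eigenfunctions on the three-dimensional torus beyond the Stein--Tomas exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study Bourgain's conjecture that normalized eigenfunctions of frequency $\lambda$ on the three-dimensional torus are $\mathcal{O}(\lambda^\veps)$ in $L^p$ for $p\leq 6$. This was known up to the Stein--Tomas exponent $p=4$, the limit of what curvature alone can give. We prove it for $p\leq 5$, on every compact flat three-manifold. The same argument lowers the exponent for the additive energy of sets of lattice points on spheres in $\ZZ^4$ from slightly below $7/3$ to $9/4$.
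\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}
Let $\TT^d=\RR^d/(2\pi\ZZ)^d$ be the square torus, equipped with normalized Lebesgue measure. An $L^2$-normalized eigenfunction of the Laplacian with frequency $\lambda\geq 2$ is a sum
\begin{equation}\label{efcn}
 e_\lambda(x)=\sum_{k\in\ZZ^d,\ |k|=\lambda}a_ke^{ik\cdot x},\qquad \sum_k|a_k|^2=1.
\end{equation}
There are $\mathcal{O}(\lambda^{d-2+\veps})$ terms, so $\|e_\lambda\|_\infty\lesssim_\veps\lambda^{\frac{d-2}{2}+\veps}$. When $d=2$, Cooke \cite{Cooke} and Zygmund \cite{Zygmund} showed that $\|e_\lambda\|_4$ is bounded. For $d\geq3$, the discrete restriction conjecture of Bourgain \cite{Bourgain93} asserts that
\begin{equation}\label{conj}
 \|e_\lambda\|_{L^p(\TT^d)}\lesssim_\veps\lambda^\veps\big(1+\lambda^{\frac{d-2}{2}-\frac dp}\big),\qquad 2\leq p\leq\infty.
\end{equation}
In particular, no power of $\lambda$ should be lost up to $p=\frac{2d}{d-2}$.

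The conjecture has been approached from both ends of the range. For small $p$ one uses the curvature of the sphere. Bourgain \cite{Bourgain13} proved \eqref{conj} for $p\leq\frac{2d}{d-1}$, and the decoupling theorem of Bourgain and Demeter \cite{BD} extended this to the Stein--Tomas exponent
\[
 p_c=\frac{2(d+1)}{d-1}.
\]
For large $p$ one estimates the kernel of the projection onto the eigenspace by the circle method. This began in \cite{Bourgain93} and gives \eqref{conj} for $d\geq4$ and $p\geq\frac{2(d-1)}{d-3}$ \cite{BD}. See \cite{Pezzi} for a recent refinement.

When $d=3$, the second method covers no finite $p$. The first stops at $p_c=4$, where \eqref{conj} already follows from the fact that circles contain few lattice points. Germain, Rydin Myerson, and Pezzi \cite{GMP} have obtained sharp bounds on $\TT^3$ for wider spectral windows. For eigenfunctions, however, we know of no previous proof of \eqref{conj} on $\TT^3$ for any $4<p<\infty$, nor of an $\mathcal{O}(\lambda^\veps)$ bound with $p>p_c$ in any dimension $d\geq3$. Our main result is such a bound.

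\begin{theorem}\label{T:main}
Let $d=3$. For every $\veps>0$, any eigenfunction as in \eqref{efcn} satisfies
\begin{equation}\label{mainbound}
 \|e_\lambda\|_{L^5(\TT^3)}\lesssim_\veps\lambda^\veps.
\end{equation}
Consequently \eqref{conj} holds for $2\leq p\leq5$, and $\|e_\lambda\|_{L^p(\TT^3)}\lesssim_\veps\lambda^{\frac12-\frac{5}{2p}+\veps}$ for $p\geq5$.
\end{theorem}

In four dimensions the argument gives a bound in terms of the number of frequencies present.

\begin{theorem}\label{T:four}
Let $d=4$ and suppose that $N$ of the coefficients in \eqref{efcn} are nonzero. Then $\|e_\lambda\|_{L^4(\TT^4)}\lesssim_\veps\lambda^\veps N^{1/16}$.
\end{theorem}

For a finite set $A\subset\ZZ^d$, let $E_s(A)$ count the solutions of $k_1+\dots+k_s=k_{s+1}+\dots+k_{2s}$ in $A$. Since $E_s(A)=\|\sum_{k\in A}e^{ik\cdot x}\|_{2s}^{2s}$, and this sum is bounded by $\#A$, the theorems have the following consequence.

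\begin{corollary}\label{C:energy}
If $A$ is a set of $N$ points of $\ZZ^d$ on the sphere $|k|=\lambda$, then
\[
 E_s(A)\lesssim_\veps\lambda^\veps N^{2s-\frac52}\quad(d=3,\ s\geq3),\qquad
 E_2(A)\lesssim_\veps\lambda^\veps N^{\frac94}\quad(d=4).
\]
\end{corollary}

For $d=s=3$ the exponent $7/2$ improves on the exponent $11/3$ of Benatar and Maffucci \cite{BM}. Mudgal \cite{Mudgal} obtained exponents $2s-\frac52+\eta_s$ with $\eta_s>0$ tending to zero as $s\to\infty$, which is the closest precursor of Theorem \ref{T:main}. For $d=4$ the conjectured exponent is $2$. Bourgain and Demeter \cite{BD45} proved the bound with $7/3$, and this was lowered to $\frac73-\frac1{2766}$ in \cite{Mudgal}.

\begin{remark}\label{R:open}
We do not prove all of \eqref{conj} on $\TT^3$: the exponents $5<p<\infty$ remain open. Theorem \ref{T:four} does not enlarge the known range of \eqref{conj} on $\TT^4$. When $N\approx\lambda^2$ it agrees with what interpolation in \cite{BD} gives, and its content is for smaller $N$.
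\end{remark}

Two examples show why it is delicate to pass $p_c$. First, let $f$ be the $L^2$-normalized exponential sum with equal coefficients and frequencies
\begin{equation}\label{parab}
 (k/n,|k|^2/n^2),\qquad k\in\ZZ^{d-1},\ |k|\leq n.
\end{equation}
Then $|f|\gtrsim\alpha=n^{\frac{d-1}2}$ on a proportion $\gtrsim\alpha^{-p_c}$ of a period cell. Thus curvature and separation of the frequencies yield nothing beyond $p_c$, and arithmetic has to be used. Second, suppose that the sphere of radius $\lambda_0$ has about $\lambda_0^{d-2}$ lattice points and that $\lambda/\lambda_0$ is an integer. Dilating these points produces an eigenfunction of frequency $\lambda$ which has size $\alpha=\lambda_0^{\frac{d-2}2}$ on a set of measure $\gtrsim\alpha^{-\frac{2d}{d-2}}$. So the conjecture is tight even at heights $\alpha$ which are small powers of $\lambda$. The known kernel estimates only control heights above $\lambda^{\frac{d-1}4}$, and when $d=3$ this is already the largest possible value of $|e_\lambda|$, up to a factor $\lambda^\veps$.

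The same threshold appears in the work of Blair and Sogge \cite{BS} on logarithmic improvements at $p_c$ in nonpositive curvature, and like them we apply a subcritical estimate to superlevel sets. They estimate one superlevel set at a time. For the heights that the kernel bounds miss, they use local bilinear estimates at a \emph{subcritical} exponent to show that a large superlevel set forces the $L^2$ mass to concentrate. The global hypothesis is then needed only for the concentrated pieces. Their argument also attaches a length scale to each height, following \cite{Bourgain91} and \cite{Sogge17}.

On $\TT^3$, our subcritical estimate is the trilinear restriction theorem of Bennett, Carbery, and Tao \cite{BCT}, which has exponent $3$. To the height $\alpha$ we attach the length scale at which the spectrum is resolved into slightly fewer than $\alpha^2$ caps. A value of size $\alpha$ then forces the \emph{entire} surrounding ball of this radius to carry more than its share of $L^2$ mass. Arithmetic enters through the variance of the local mass, and shows that the proportion of such balls is at most about $\alpha^{-2}$. The exponent in \eqref{mainbound} is $3+2$.

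Combining a local restriction estimate with an $L^2$ bound on the fluctuations of a square function is also the mechanism of the high--low method, used for the parabola by Guth, Maldague, and Wang \cite{GMW}, building on \cite{GSW}. The variance of the local mass of toral eigenfunctions has been studied by Lester and Rudnick \cite{LR} and by Granville and Wigman \cite{GW}. Our passage from multilinear to linear bounds is the method of Bourgain and Guth \cite{BG}, with lower-dimensional decoupling as in \cite{BD}.

\subsection*{Outline of the work}
In \S\ref{S:weak} we recall the classical $L^4$ argument, localize it, and deduce weak bounds for functions with transversal spectra. Theorem \ref{T:weak} is the central estimate of the paper. In \S\ref{S:main} we verify its arithmetic hypothesis, state the corresponding linear estimate as Theorem \ref{T:linear}, and conclude Theorems \ref{T:main} and \ref{T:four}. The linear estimate is proved in \S\ref{S:linear}. The last section treats general flat manifolds and the limits of the method.

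\subsection*{Mean values}
We work with finite sums $f(x)=\sum a_\xi e^{i\xi\cdot x}$ on $\RR^d$, and call $\{\xi:a_\xi\neq0\}$ the spectrum of $f$. In any one argument, all spectra are assumed to lie in a single translate of a lattice. The functions $|f|$ then have a common period lattice. We write $\EE$ for the mean over a period cell, $\|f\|_p=(\EE|f|^p)^{1/p}$, and $|E|=\EE\mathbf 1_E$ for a periodic set $E$. These quantities do not change when an invertible affine map is applied to all the frequencies. Norms with respect to Lebesgue measure are written $\|\cdot\|_{L^p(\RR^d)}$.

\begin{notation}
Constants in $\lesssim$ and $\mathcal{O}(\cdot)$ depend on the dimension and on any subscripts, unless stated otherwise. We write $x=(x',x_d)$, and $B(y,R)$ is a closed ball. Throughout, $0<\delta\leq1/2$ and $r\geq1$. We fix a Schwartz function $\zeta$ with Fourier support in $B(0,1/2)$ such that $\|\zeta\|_{L^2(\RR^d)}=1$ and $|\zeta|\gtrsim1$ on $B(0,1)$.
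\end{notation}

\section{Review of the $L^4$ argument and improved weak bounds for transversal modes}\label{S:weak}

\subsection{The $L^4$ argument and the local mass}
For a finite set $S\subset\RR^d$, put
\[
 \nu_S(h)=\#\{\xi\in S:\xi-h\in S\}.
\]
If $f$ has spectrum $S$, then $|f|^2=\sum_hc(h)e^{ih\cdot x}$ with $c(h)=\sum_\xi a_\xi\overline{a_{\xi-h}}$. By Cauchy--Schwarz,
\begin{equation}\label{CS}
 |c(h)|^2\leq\nu_S(h)\sum_\xi|a_\xi|^2|a_{\xi-h}|^2.
\end{equation}
If $\nu_S(h)\leq r$ for all $h\neq0$, summing in $h$ gives $\|f\|_4^4\leq(1+r)\|f\|_2^4$. This is the classical proof of the $L^4$ bounds on $\TT^2$ and $\TT^3$. We shall use that the sum over \emph{short} vectors $h\neq0$ is much smaller than the full sum.

For the application to $\TT^4$ we have to allow some exceptional differences. We say that a finite set $A$ has \emph{multiplicity at most $r$} if
\begin{equation}\label{mult}
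 \sum_{h\neq0,\ \nu_S(h)>r}\nu_S(h)\leq2\,\#S\qquad\text{for every }S\subset A.
\end{equation}
This property passes to subsets and to images under invertible affine maps. In the application to $\TT^3$ the sum will be empty.

Define the local mass of $f$ at scale $R$ by
\[
 G_Rf(y)=R^{-d}\int_{\RR^d}|f(x)|^2\Big|\zeta\Big(\frac{x-y}R\Big)\Big|^2dx.
\]

\begin{lemma}\label{L:variance}
Suppose that $\|f\|_2\leq1$, that the spectrum $S$ of $f$ has multiplicity at most $r$, and that $a\leq|a_\xi|\leq2a$ on $S$ for some $a>0$. Suppose also that $\sum_{\xi\in Q}|a_\xi|^2\leq\mu$ for every dyadic cube $Q$ of side $2^{-k}$. Then for all $R\geq2^k$,
\begin{equation}\label{variance}
 \EE\big[(G_Rf)^2\,\mathbf 1_{\{G_Rf>18\}}\big]\lesssim r\mu.
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
 G_Rf(y)=\sum_hc(h)\,\omega(Rh)\,e^{ih\cdot y},\qquad\omega(h)=\int|\zeta(u)|^2e^{ih\cdot u}du,
\]
where $|\omega|\leq1$ and $\omega$ is supported in $B(0,1)$. Let $G'$ consist of the terms with $h=0$ or $\nu_S(h)>r$, and let $G''$ consist of the others. Since $|c(h)|\leq4a^2\nu_S(h)$, \eqref{mult} gives
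\[
 |G'|\leq1+8a^2\,\#S\leq9.
\]
A ball of radius $1/R$ meets $\mathcal{O}(1)$ dyadic cubes of side $2^{-k}$. Hence Parseval's identity and \eqref{CS} give
\[
 \EE|G''|^2\leq r\sum_{|\xi-\eta|\leq1/R}|a_\xi|^2|a_\eta|^2\lesssim r\mu.
\]
Finally, $G_Rf\leq2|G''|$ wherever $G_Rf>18$.
\end{proof}

\subsection{Improved weak bounds for transversal modes}
Let $\Sigma_1,\dots,\Sigma_d\subset B(0,10)$ be graphs of smooth functions over closed balls in $\RR^{d-1}$. Assume that for some $\kappa>0$,
\begin{equation}\label{transversal}
 |\det(n_1,\dots,n_d)|\geq\kappa\quad\text{whenever $n_j$ is a unit normal to $\Sigma_j$ for each $j$}.
\end{equation}
The multilinear restriction theorem \cite[Theorem 1.16 and Lemma 2.2]{BCT} states that if $R\geq1$ and $\Phi_j\in L^2(\RR^d)$ has Fourier support within $1/R$ of $\Sigma_j$, then
\begin{equation}\label{BCT}
 \Big\|\prod_{j=1}^d\Phi_j\Big\|_{L^{\frac2{d-1}}(B(y,R))}\lesssim_\veps R^{\veps-\frac d2}\prod_{j=1}^d\|\Phi_j\|_{L^2(\RR^d)}.
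\end{equation}
Here, and through the proof of the next theorem, constants may also depend on $\kappa$, on the radii of the balls, and on a bound for the $C^2$ norms of the graphing functions. If $f_j$ has spectrum in $\Sigma_j$, we may take $\Phi_j=\zeta((\cdot-y)/R)f_j$ and obtain
\begin{equation}\label{localBCT}
 R^{-d}\int_{B(y,R)}\prod_{j=1}^d|f_j|^{\frac2{d-1}}dx\lesssim_\veps R^\veps\prod_{j=1}^d\big(G_Rf_j(y)\big)^{\frac1{d-1}}.
\end{equation}

\begin{theorem}\label{T:weak}
For $j=1,\dots,d$, let $A_j\subset\Sigma_j$ be $\delta$-separated with multiplicity at most $r$. Let $f_j$ have spectrum in $A_j$ and $\|f_j\|_2\leq1$. Then for $\alpha\geq1$,
\begin{equation}\label{weak}
 \big|\{x:\min_j|f_j(x)|>\alpha\}\big|\lesssim_\veps\delta^{-\veps}\,r\,\alpha^{-\frac{2d}{d-1}-2}.
\end{equation}
\end{theorem}

\begin{proof}
Set
\begin{equation}\label{mudef}
 \ell=C_0\log^2(1/\delta),\qquad\mu=(C_1\ell/\alpha)^2,
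\end{equation}
where $C_0$ and $C_1\geq4$ are large dimensional constants. If $\mu\geq1$ then $\alpha\leq C_1\ell$ and \eqref{weak} is trivial, so assume $\mu<1$.

We first split each $f_j=\sum a_\xi e^{i\xi\cdot x}$ into pieces, each with its own length scale. The terms with $|a_\xi|^2>\mu$ contribute at most $\mu^{-1/2}\leq\alpha/4$ to $|f_j|$. The terms with $|a_\xi|\leq1/\#A_j$ contribute at most $1\leq\alpha/4$. Call a dyadic cube $Q$ \emph{light} if $\sum_{\xi\in Q}|a_\xi|^2\leq\mu$, the sum being over the full spectrum of $f_j$. For each frequency $\xi$ not in the two classes just described, let $k(\xi)$ be the least $k\geq0$ such that the dyadic cube of side $2^{-k}$ containing $\xi$ is light. A cube of diameter less than $\delta$ containing $\xi$ contains no other frequency, so $k(\xi)$ exists and $2^{k(\xi)}\lesssim\delta^{-1}$.

Group these frequencies according to the value of $k(\xi)$ and the dyadic size of $|a_\xi|$. Since $\#A_j\lesssim\delta^{-d}$, this produces at most $\ell$ pieces if $C_0$ is large. A piece $F$ on whose spectrum $k(\xi)=k$ has two properties:
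\begin{enumerate}
\item[(i)] $F$ satisfies the hypotheses of Lemma \ref{L:variance} with these values of $k$ and $\mu$;
\item[(ii)] the spectrum of $F$ is covered by $\mathcal{O}(\mu^{-1})$ cubes of side $2^{-k}$.
\end{enumerate}
Indeed, every dyadic cube of side $2^{-k}$ meeting the spectrum of $F$ is light, which gives (i). If $k\geq1$, the parent of such a cube is not light, and there are at most $\mu^{-1}$ such parents. If $k=0$, there are $\mathcal{O}(1)$ cubes. This gives (ii).

If $|f_j(x)|>\alpha$, then some piece of $f_j$ has modulus greater than $\alpha/(2\ell)$ at $x$. The set in \eqref{weak} is therefore covered by at most $\ell^d$ sets of the form
\[
 E=\{x:\min_j|F_j(x)|>\alpha/(2\ell)\},
\]
where $F_j$ is a piece of $f_j$, with index $k_j$, say. Fix one of these sets. Choose $m$ so that $k_m$ is the largest of the $k_j$, and put
\[
 R=2^{k_m}\lesssim\delta^{-1},\qquad G=\max_jG_RF_j.
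\]

The main claim is that
\begin{equation}\label{excess}
 G(y)>18\quad\text{whenever }B(y,R)\cap E\neq\emptyset.
\end{equation}
To see this, let $\Phi=\zeta((\cdot-y)/R)F_m$. By (ii), its Fourier support has Lebesgue measure $\mathcal{O}(\mu^{-1}R^{-d})$. If $x\in B(y,R)\cap E$, then Fourier inversion, Cauchy--Schwarz, and Plancherel's theorem give
\[
 \frac{\alpha^2}{4\ell^2}<|F_m(x)|^2\lesssim|\Phi(x)|^2\lesssim\mu^{-1}R^{-d}\|\Phi\|_{L^2(\RR^d)}^2=\mu^{-1}G_RF_m(y),
\]
with dimensional constants. By \eqref{mudef} this says that $G_RF_m(y)\gtrsim C_1^2$, and \eqref{excess} follows when $C_1$ is large.

We now combine \eqref{excess} with \eqref{localBCT}. Since $\frac d{d-1}\leq2$, for every $y$ we have
\begin{align*}
 \Big(\frac\alpha{2\ell}\Big)^{\frac{2d}{d-1}}R^{-d}\int_{B(y,R)}\mathbf 1_E\,dx
 &\lesssim_\veps R^\veps\,G(y)^{\frac d{d-1}}\,\mathbf 1_{\{G(y)>18\}}\\
 &\leq R^\veps\sum_{j=1}^d\big(G_RF_j(y)\big)^2\,\mathbf 1_{\{G_RF_j(y)>18\}}.
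\end{align*}
Take the mean in $y$. By (i) and the fact that $R\geq2^{k_j}$ for all $j$, Lemma \ref{L:variance} applies to each term on the right. Hence
\[
 |E|\lesssim_\veps\delta^{-\veps}(\ell/\alpha)^{\frac{2d}{d-1}}\,r\mu\lesssim\delta^{-\veps}\,r\,(\ell/\alpha)^{\frac{2d}{d-1}+2}.
\]
Summing over the sets $E$ and absorbing the powers of $\ell$ into $\delta^{-\veps}$ proves \eqref{weak}.
\end{proof}

We need this estimate inside small caps of the sphere, with constants independent of the size of the cap. From here through \S\ref{S:linear}, let
\begin{equation}\label{triples}
 (d,p,\gamma)=(3,5,1)\qquad\text{or}\qquad(d,p,\gamma)=(4,4,\tfrac12).
\end{equation}
Given $0<\sigma\leq1/10$ and $K\geq2$, we call $c_1,\dots,c_d\in\Sph^{d-1}$ \emph{transversal} if
\begin{equation}\label{Ktrans}
 \max_j|c_j\cdot v|>3\sigma/K\qquad\text{for every unit vector }v.
\end{equation}

\begin{corollary}\label{C:multilinear}
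Let $A\subset\Sph^{d-1}$ be $\delta$-separated with multiplicity at most $r$. Let $c_1,\dots,c_d$ be transversal and lie within $\sigma$ of a point $c\in\Sph^{d-1}$. If $f_j$ has spectrum in $A\cap B(c_j,\sigma/K)$ and $\|f_j\|_2\leq1$, then
\begin{equation}\label{strong}
 \big\|\min_j|f_j|\big\|_p^p\lesssim_{K,\veps}\delta^{-\veps}r^\gamma.
\end{equation}
\end{corollary}

\begin{proof}
Rotate so that $c=(0,\dots,0,1)$, and let
\begin{equation}\label{Ldef}
 L\xi=(\sigma\xi',\sigma^2\xi_d).
\end{equation}
The map $\xi\mapsto L^{-1}(\xi-c)$ does not decrease distances. Near $c$ it takes the sphere to the graph of
\[
 \psi_\sigma(\eta)=\sigma^{-2}\big(\sqrt{1-\sigma^2|\eta|^2}-1\big),\qquad|\eta|\leq2,
\]
whose derivatives are bounded uniformly in $\sigma$. It takes the spectrum of $f_j$ into the part $\Sigma_j$ of this graph lying over $|\eta-c_j'/\sigma|\leq1/K$.

Suppose that $\xi_j\in\Sph^{d-1}$ is mapped into $\Sigma_j$. Then $|\xi_j-c_j|\leq2\sigma/K$. By \eqref{Ktrans}, all singular values of the matrix with rows $\xi_1,\dots,\xi_d$ are at least $\sigma/K$. The largest is at least $1$, so the determinant has modulus at least $(\sigma/K)^{d-1}$. The vector $(\xi_j'/\sigma,(\xi_j)_d)$ is normal to $\Sigma_j$ at the image of $\xi_j$ and has length at most $3$. Thus \eqref{transversal} holds with $\kappa=3^{-d}K^{1-d}$.

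Write $E_\alpha=\{\min_j|f_j|>\alpha\}$ for $\alpha\geq1$. When $d=3$, Theorem \ref{T:weak} gives $|E_\alpha|\lesssim_{K,\veps}\delta^{-\veps}r\alpha^{-5}$. When $d=4$, it gives $|E_\alpha|\lesssim_{K,\veps}\delta^{-\veps}r\alpha^{-14/3}$. In this case we also use the discrete restriction estimate \cite[Theorem 2.2]{BD}, which states that
\[
 \|f\|_{p_c}\lesssim_\veps\delta^{-\veps}\|f\|_2
\]
if the spectrum of $f$ is a $\delta$-separated subset of $\Sph^{d-1}$. Applied to $f_1$, it gives $|E_\alpha|\lesssim_\veps\delta^{-\veps}\alpha^{-10/3}$, and we take the geometric mean of the two bounds. In both dimensions, therefore,
\[
 \alpha^p|E_\alpha|\lesssim_{K,\veps}\delta^{-\veps}r^\gamma,\qquad\alpha\geq1.
\]
Since $|f_j|\lesssim\delta^{-d/2}$, integrating in $\alpha$ loses only a logarithm of $1/\delta$.
\end{proof}

\section{The proof of the main theorems}\label{S:main}

\subsection{Lattice points on circles}
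The only arithmetic we need is the following classical bound. We include the proof because uniformity in the ellipse is essential.

\begin{lemma}\label{L:ellipse}
Any ellipse in a two-dimensional affine plane of $\RR^d$ contains $\mathcal{O}_\veps(\lambda^\veps)$ points of $\ZZ^d\cap B(0,\lambda)$.
\end{lemma}

\begin{proof}
The projection onto some pair of coordinates is injective on the plane, so we may assume $d=2$. We may also assume that the ellipse contains five of the points. They determine its equation up to a scalar, and by Cramer's rule the equation can be written
\[
 ax^2+bxy+cy^2+a'x+b'y+c'=0
\]
with integer coefficients of size $\mathcal{O}(\lambda^8)$. Here $\Delta=4ac-b^2>0$. The injective substitution
\[
 u=\Delta y+2ab'-a'b,\qquad v=2ax+by+a'
\]
turns this into $u^2+\Delta v^2=n$, for an integer $1\leq n\leq\lambda^{\mathcal{O}(1)}$. Each solution gives an algebraic integer $u+v\sqrt{-\Delta}$ of norm $n$ in an imaginary quadratic field. Such a field has at most six units, and it has no more ideals of norm $n$ than $n$ has divisors. The divisor bound completes the proof.
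\end{proof}

The next lemma converts this into \eqref{mult}. For $d=4$ it rests on the fact that two hyperplane sections of the sphere share few lattice points, which was also used in \cite{BD45} and \cite{Mudgal}.

\begin{lemma}\label{L:mult}
Let $A\subset\Sph^{d-1}$ have $N\geq1$ elements, at most $b$ of which lie on any circle, where $b\geq1$. Then $A$ has multiplicity at most $b$ if $d=3$, and at most $2\sqrt{bN}$ if $d=4$.
\end{lemma}

\begin{proof}
Fix $S\subset A$, and for $h\neq0$ let $S_h=\{\xi\in S:\xi-h\in S\}$. This set lies in the hyperplane $2\xi\cdot h=|h|^2$. When $d=3$ it follows that $\#S_h\leq b$, so the sum in \eqref{mult} is empty for $r=b$.

Let $d=4$ and $r=2\sqrt{bN}$. Distinct vectors $h$ give distinct hyperplanes, since $h/2$ is the point of the hyperplane nearest the origin. Hence $\#(S_h\cap S_{\tilde h})\leq b$ for $h\neq\tilde h$. Let $H=\{h\neq0:\#S_h>r\}$ and $m=\lceil\sqrt{N/b}\,\rceil$. If $H'\subset H$ has at most $m$ elements, then each $S_h$ with $h\in H'$ shares at most $(m-1)b\leq r/2$ points with the others. At least half of its points thus belong to it alone, and
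\begin{equation}\label{private}
 \sum_{h\in H'}\#S_h\leq2\,\#S.
\end{equation}
If $\#H'=m$, the left side would exceed $mr\geq2N$, which is impossible. So $\#H<m$, and \eqref{private} with $H'=H$ is \eqref{mult}.
\end{proof}

\subsection{Concluding the argument}
The linear counterpart of Corollary \ref{C:multilinear} is the following theorem, whose proof occupies \S\ref{S:linear}.

\begin{theorem}\label{T:linear}
Let $(d,p,\gamma)$ be as in \eqref{triples}. Let $A\subset\Sph^{d-1}$ be a $\delta$-separated subset of a lattice, with multiplicity at most $r$. If $f$ has spectrum in $A$, then
\[
 \|f\|_p\lesssim_\veps\delta^{-\veps}r^{\gamma/p}\|f\|_2.
\]
\end{theorem}

\begin{proof}[Proof of Theorems \ref{T:main} and \ref{T:four}]
Let $f(x)=e_\lambda(x/\lambda)$. Its spectrum $A$ is a $\lambda^{-1}$-separated subset of $\Sph^{d-1}\cap\lambda^{-1}\ZZ^d$. By Lemmas \ref{L:ellipse} and \ref{L:mult}, $A$ has multiplicity at most $r$, where $r\lesssim_\veps\lambda^\veps$ if $d=3$ and $r\lesssim_\veps\lambda^\veps N^{1/2}$ if $d=4$. Theorem \ref{T:linear} now gives \eqref{mainbound} and Theorem \ref{T:four}. The remaining assertions of Theorem \ref{T:main} follow from H\"older's inequality and $\|e_\lambda\|_\infty\lesssim_\veps\lambda^{1/2+\veps}$.
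\end{proof}

\section{Decoupling and linear estimates}\label{S:linear}
Here we prove Theorem \ref{T:linear} by the broad--narrow method of \cite{BG}. The point is that the narrow part calls for decoupling only in $d-1$ dimensions, where it holds up to $p=\frac{2d}{d-2}$. Both exponents in \eqref{triples} lie in this range.

\subsection{The decomposition and the key lemma}
Fix a nonempty set $A$ as in the theorem. For $0<\sigma\leq1/10$, let $D(\sigma)$ be the least constant such that $\|f\|_p\leq D(\sigma)\|f\|_2$ whenever $f$ has spectrum in $A\cap B(c,\sigma)$ for some $c\in\Sph^{d-1}$. It is finite, and $D(\sigma)=1$ when $\sigma<\delta/2$.

\begin{lemma}\label{L:recursion}
For $K\geq2$ and $\veps>0$,
\begin{equation}\label{recursion}
 D(\sigma)\leq C_\veps K^\veps D(\sigma/K)+C_{K,\veps}\,\delta^{-\veps}r^{\gamma/p}.
\end{equation}
\end{lemma}

Given the lemma, choose $K=K(\veps)$ so that $C_\veps\leq K^\veps$. Let $m$ be the least integer with $K^{-m}<\delta$, so that $K^m\leq K/\delta$. Applying \eqref{recursion} $m$ times gives
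\[
 D(1/10)\leq K^{2\veps m}\big(1+mC_{K,\veps}\,\delta^{-\veps}r^{\gamma/p}\big)\lesssim_\veps\delta^{-4\veps}r^{\gamma/p}.
\]
The sphere is covered by $\mathcal{O}(1)$ caps of radius $1/10$, so Theorem \ref{T:linear} follows.

To prove the lemma, let $f$ have spectrum in $A\cap B(c,\sigma)$ and $\|f\|_2=1$. After a rotation, $c=(0,\dots,0,1)$. Choose a maximal $\sigma/K$-separated subset $\{c_\tau\}$ of the spectrum, and partition the spectrum into sets $\tau\subset B(c_\tau,\sigma/K)$. This gives $f=\sum_\tau f_\tau$ with $J\lesssim K^{d-1}$ terms. By orthogonality,
\begin{equation}\label{pieces}
 \Big(\sum_\tau\|f_\tau\|_p^2\Big)^{1/2}\leq D(\sigma/K).
\end{equation}

With $L$ as in \eqref{Ldef}, let $P=\{x:|Lx|\leq K^2\}$, and let $V$ be its volume. For $y\in\RR^d$ set
\[
 [F]_y=\Big(V^{-1}\int_{y+P}|F|^pdx\Big)^{1/p},\qquad\text{so that}\qquad\EE_y[f]_y^p=\|f\|_p^p.
\]
Let $\mathcal T(y)$ be the set of $\tau$ with $[f_\tau]_y\geq[f]_y/(2J)$. By the triangle inequality,
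\begin{equation}\label{significant}
 [f]_y\leq2\Big[\sum_{\tau\in\mathcal T(y)}f_\tau\Big]_y.
\end{equation}
Call $y$ \emph{broad} if some $d$ of the points $c_\tau$, $\tau\in\mathcal T(y)$, satisfy \eqref{Ktrans}, and \emph{narrow} otherwise.

If $y$ is narrow, there is a unit vector $v$ such that
\begin{equation}\label{narrow}
 |c_\tau\cdot v|\leq3d\sigma/K\qquad\text{for all }\tau\in\mathcal T(y).
\end{equation}
This is clear if these $c_\tau$ do not span $\RR^d$. Otherwise choose $d$ of them whose determinant has maximal modulus, and take a vector $v$ for which \eqref{Ktrans} fails for this basis. By Cramer's rule, every $c_\tau$ with $\tau\in\mathcal T(y)$ is a combination of the basis vectors with coefficients in $[-1,1]$. This gives \eqref{narrow}.

\subsection{The narrow contribution}
We use the decoupling theorem \cite[Theorem 1.1]{BD} in its parabolically rescaled form (see \cite[\S4 and \S7]{BD}). Let $n\geq2$ and $2\leq p\leq\frac{2(n+1)}{n-1}$. Let $\{\theta\}$ be a boundedly overlapping family of caps of $\Sph^{n-1}$ of radius comparable to $\sigma/K$, all contained in a cap of radius $\mathcal{O}(\sigma)$. If $\Phi_\theta$ has Fourier support within $\mathcal{O}(\sigma^2/K^2)$ of $\theta$, then
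\begin{equation}\label{decoupling}
 \Big\|\sum_\theta\Phi_\theta\Big\|_{L^p(\RR^n)}\lesssim_\veps K^\veps\Big(\sum_\theta\|\Phi_\theta\|_{L^p(\RR^n)}^2\Big)^{1/2}.
\end{equation}
The constant is independent of $\sigma$, since the functions $\psi_\sigma$ have uniformly bounded derivatives and uniformly definite Hessians.

Let $y$ be narrow, let $v$ satisfy \eqref{narrow}, and put $\zeta_y(x)=\zeta(K^{-2}L(x-y))$. For $\tau\in\mathcal T(y)$, any point in the Fourier support of $\zeta_yf_\tau$ has the form $\eta=\xi+u$, where $\xi\in\tau$, $|u'|\leq\sigma K^{-2}$, and $|u_d|\leq\sigma^2K^{-2}$. Since $|\xi'|\leq\sigma$,
\[
 |\eta|^2=1+\mathcal{O}(\sigma^2/K^2),\qquad|\eta\cdot v|\lesssim\sigma/K,\qquad|\eta-c_\tau|\lesssim\sigma/K.
\]
The orthogonal projection of $\eta$ to $v^\perp$ therefore has length $1+\mathcal{O}(\sigma^2/K^2)$ and lies within $\mathcal{O}(\sigma/K)$ of $c_\tau$. The points $c_\tau$ are $\sigma/K$-separated and lie in $B(c,\sigma)$. Hence the restrictions of the functions $\zeta_yf_\tau$, $\tau\in\mathcal T(y)$, to any translate of $v^\perp$ satisfy the hypotheses of \eqref{decoupling} with $n=d-1$.

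Apply \eqref{decoupling} on each translate and use Minkowski's inequality in the direction $v$. Since $|\zeta_y|\gtrsim1$ on $y+P$, \eqref{significant} gives
\[
 [f]_y\lesssim_\veps K^\veps\Big(\sum_\tau V^{-2/p}\|\zeta_yf_\tau\|_{L^p(\RR^d)}^2\Big)^{1/2},
\]
where we have enlarged the sum to include all $\tau$. Now $\EE_yV^{-1}\|\zeta_yf_\tau\|_{L^p(\RR^d)}^p\lesssim\|f_\tau\|_p^p$. Another use of Minkowski's inequality, followed by \eqref{pieces}, yields
\begin{equation}\label{narrowbd}
 \big(\EE_y\,\mathbf 1_{\{y\text{ narrow}\}}[f]_y^p\big)^{1/p}\lesssim_\veps K^\veps D(\sigma/K).
\end{equation}

\subsection{The broad contribution and the proof of Lemma \ref{L:recursion}}
The function $e^{-ix_d}f_\tau$ has spectrum in $L(B(0,2))$. It is thus reproduced by convolution with $(\det L)\phi(Lx)$, where $\phi$ is a fixed Schwartz function with $\hat\phi=1$ on $B(0,2)$. Let $w$ be the probability density proportional to $(1+|Lu|)^{-d-1}$. We obtain
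\[
 \sup_{y+P}|f_\tau|\lesssim_K\int|f_\tau(y-u)|\,w(u)\,du.
\]
If $y$ is broad, there are $\tau_1,\dots,\tau_d\in\mathcal T(y)$ with transversal centers. Since $p\geq d$, the definition of $\mathcal T(y)$ and Jensen's inequality give
\[
 [f]_y^p\lesssim_K\prod_{j=1}^d[f_{\tau_j}]_y^{p/d}\lesssim_K\int\prod_{j=1}^d|f_{\tau_j}(y-u_j)|^{p/d}\,w(u_j)\,du_1\cdots du_d.
\]
Sum over the $\mathcal{O}_K(1)$ tuples with transversal centers and take the mean in $y$. This gives
\begin{equation}\label{broadprep}
 \big(\EE_y\,\mathbf 1_{\{y\text{ broad}\}}[f]_y^p\big)^{1/p}\leq C_K\sup\Big\|\prod_{j=1}^d|F_j|^{1/d}\Big\|_p,
\end{equation}
where the supremum is over these tuples and over all translates $F_j$ of $f_{\tau_j}$.

Translation changes neither the spectrum nor the norms of a function. So Corollary \ref{C:multilinear} applies to $F_1,\dots,F_d$, and $\|F_j\|_p\leq D(\sigma/K)$. For every $t>0$ we have the pointwise inequality
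\[
 \prod_j|F_j|^{1/d}\leq\big(\min_j|F_j|\big)^{\frac1d}\big(\max_j|F_j|\big)^{1-\frac1d}\leq t^{1-d}\min_j|F_j|+t\max_j|F_j|.
\]
Taking $t=1/(dC_K)$, we see that \eqref{broadprep} is at most
\[
 C_{K,\veps}\,\delta^{-\veps}r^{\gamma/p}+D(\sigma/K).
\]
Together with \eqref{narrowbd}, this proves \eqref{recursion}. \qed

\section{Weaker arithmetic conditions}\label{S:general}
The square lattice entered the proof only through the separation of its points and through Lemma \ref{L:ellipse}. That lemma is uniform over all ellipses, so no rationality of the metric is needed.

\begin{theorem}\label{T:flat}
Let $(M,g)$ be a compact connected flat three-manifold without boundary. If $(\Delta_g+\lambda^2)e_\lambda=0$ and $\lambda\geq2$, then
\[
 \|e_\lambda\|_{L^5(M)}\lesssim_{M,g,\veps}\lambda^\veps\|e_\lambda\|_{L^2(M)}.
\]
Likewise, Theorem \ref{T:four} holds on every flat four-dimensional torus, with a constant depending on the torus.
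\end{theorem}

\begin{proof}
By Bieberbach's theorem, $M$ has a finite Riemannian cover by a flat torus. Lifting preserves eigenfunctions and normalized $L^p$ norms, so it suffices to treat tori. The frequencies of $e_\lambda$ then lie in $\Lambda\ZZ^d\cap\lambda\Sph^{d-1}$ for a fixed invertible matrix $\Lambda$. The map $\Lambda^{-1}$ takes them into $\ZZ^d\cap B(0,C_\Lambda\lambda)$ and takes circles to ellipses. By Lemma \ref{L:ellipse}, any circle contains $\mathcal{O}_{\Lambda,\veps}(\lambda^\veps)$ of them. Lemma \ref{L:mult} and Theorem \ref{T:linear} now apply as before, with $\delta$ a small multiple of $\lambda^{-1}$.
\end{proof}

\begin{remark}
The bound \eqref{weak} is attained, up to the factor $\delta^{-\veps}$. Take the points \eqref{parab} lying over $d$ small fixed balls centered at the vertices of a simplex, with equal coefficients. A nonzero difference confines $k$ to a hyperplane, so we may take $r\approx n^{d-2}$. At a height $\alpha\approx n^{\frac{d-1}2}$, the left side of \eqref{weak} is $\gtrsim n^{-d-1}\approx r\alpha^{-\frac{2d}{d-1}-2}$. The gain over decoupling on $\TT^3$ comes from the fact that on the sphere $r$ is $\mathcal{O}(\lambda^\veps)$.
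\end{remark}

\begin{remark}
To reach $p=6$ on $\TT^3$ by this argument, it would suffice to replace \eqref{variance}, for the rescaled spherical spectra that occur above, by
\[
 \EE\big[(G_Rf)^{3/2}\,\mathbf 1_{\{G_Rf>18\}}\big]\lesssim_\veps\lambda^\veps\mu^{3/2}.
\]
We are not able to prove this. It appears to require information about additive relations among six or more lattice points on the sphere, whereas Lemma \ref{L:variance} uses only relations among four.
\end{remark}

\end{document}
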